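# Every acylindrical action has a quasi-tree model with the same loxodromic elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Osin proved that a group with a non-elementary acylindrical action on a hyperbolic space has such an action on one of its Cayley graphs. Balasubramanya showed that this Cayley graph can be taken to be a quasi-tree. In both theorems the new action may lose loxodromic elements of the old one. We show that none need be lost: every acylindrical action on a hyperbolic space, cobounded or not, can be replaced by an acylindrical action on a quasi-tree Cayley graph with exactly the same loxodromic elements. We also prove versions for arbitrary actions on hyperbolic spaces. In particular, every hyperbolic group acts acylindrically on a single quasi-tree on which all its elements of infinite order are loxodromic.

## 1. Introduction

All actions are isometric and all hyperbolic spaces are geodesic. A *quasi-tree* is a connected graph quasi-isometric to a tree. Suppose $G$ acts on a hyperbolic space $X$ with base point $o$. We write $|x-y|$ for distance in $X$, and for $Y\subseteq X$ we put
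$$G_\varepsilon(Y)=\{f\in G: |y-fy|\le\varepsilon\text{ for all }y\in Y\}.$$

The action is *acylindrical* if for every $\varepsilon$ there are $R,N$ such that $|G_\varepsilon(x,y)|\le N$ whenever $|x-y|\ge R$. It is *acylindrical along* a subgroup $H$ if this holds for $x,y\in Ho$. A loxodromic element $g$ is *WPD* if for every $\varepsilon$ the set $G_\varepsilon(o,g^Mo)$ is finite for some $M\ge 1$. A finitely generated subgroup is *undistorted in $X$* if its orbit map is a quasi-isometric embedding.

### Previous results

The main theorem of Osin [O, Theorem 1.2], which builds on [DGO], says that the following are equivalent.

- (AH₁) $G$ acts acylindrically and non-elementarily on a hyperbolic Cayley graph of $G$.
- (AH₂) $G$ acts acylindrically and non-elementarily on a hyperbolic space.
- (AH₃) $G$ is not virtually cyclic and acts on a hyperbolic space with a loxodromic WPD element.
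- (AH₄) $G$ has a proper infinite hyperbolically embedded subgroup.

By [O, Theorem 1.4], one prescribed loxodromic WPD element can be kept loxodromic in (AH₁).

The strongest form of (AH₁) that I know of is due to Balasubramanya [Ba]: the Cayley graph can be taken to be a quasi-tree. Bestvina, Bromberg, Fujiwara and Sisto [BBFS] gave another proof, together with acylindricity criteria for the projection complexes and quasi-trees of metric spaces of [BBF]. Sisto [BFG, Appendix] gave an elementary way to make an action cobounded while keeping finitely many elements loxodromic or WPD.

These results do not preserve the set of all loxodromic elements. Projection complexes require a family of subspaces with uniformly bounded mutual projections. The family of all axes does not have this property, because one axis can follow another for arbitrarily many periods. Quasi-trees that see all the expected loxodromic elements were known in special cases, such as right-angled Artin groups [KK]. The lack of a well-understood quasi-tree for mapping class groups is noted in the introduction of [Ke].

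### New results

**Theorem 1.** *Let $G$ act acylindrically on a hyperbolic space $X$. Let $H_1,\dots,H_k$, $k\ge0$, be finitely generated virtually free subgroups that are undistorted in $X$. Then $G$ has a generating set $S$ whose Cayley graph $\Gamma=\Gamma(G,S)$ has the following properties.*

*(a) $\Gamma$ is a quasi-tree.*

*(b) The action of $G$ on $\Gamma$ is acylindrical.*

*(c) There is $C$ such that $|g|_S\le C|o-go|+C$ for all $g\in G$.*

*(d) An element of $G$ is loxodromic on $\Gamma$ if and only if it is loxodromic on $X$.*

*(e) Each $H_i$ is undistorted in $\Gamma$.*

By [O, Theorem 1.1], a group acting acylindrically on a hyperbolic space has bounded orbits if and only if it has no loxodromic element. It acts non-elementarily if and only if it has a loxodromic element and is not virtually cyclic. So $X$ and $\Gamma$ also have the same elliptic subgroups and the same non-elementary subgroups.

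Acylindricity of the original action can be weakened. Call a set $\mathcal L$ of loxodromic elements *uniformly WPD* if for every $\varepsilon$ there are $M,N\ge1$ such that
$$|G_\varepsilon(x,h^Mx)|\le N$$
for every $x\in X$ and every loxodromic $h\in G$ with the same pair of limit points as some element of $\mathcal L$.

**Theorem 2.** *Let $G$ act on a hyperbolic space $X$, and let $\mathcal L$ be a uniformly WPD set, possibly empty. Let $H_1,\dots,H_k$ be finitely generated virtually free subgroups, undistorted in $X$, along which the action is acylindrical. Then there is a Cayley graph $\Gamma$ of $G$ satisfying (a), (b), (c) and (e) on which every element of $\mathcal L$ is loxodromic.*

The next theorem makes no assumption on the action.

**Theorem 3.** *Let $G$ act on a hyperbolic space $X$. There is a Cayley graph $\Gamma$ of $G$ satisfying (a) and (c) whose loxodromic elements are exactly the loxodromic WPD elements of the action on $X$. All of them are WPD on $\Gamma$.*

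For a loxodromic WPD element $g$, Theorem 2 applies with $H_1=\langle g\rangle$ (Lemma 2.4). This gives (AH₃) ⇒ (AH₁) in Balasubramanya's strong form, without hyperbolically embedded subgroups or projection complexes. More generally, the equivalence of the three conditions on actions extends to arbitrary sets of elements.

**Corollary 4.** *For any subset $\mathcal L$ of a group $G$, the following are equivalent.*

1. *$G$ acts acylindrically on a quasi-tree Cayley graph on which all elements of $\mathcal L$ are loxodromic.*
2. *$G$ acts acylindrically on a hyperbolic space on which all elements of $\mathcal L$ are loxodromic.*
3. *$G$ acts on a hyperbolic space so that $\mathcal L$ is uniformly WPD.*

**Corollary 5.**

1. *Every hyperbolic group acts acylindrically on a quasi-tree Cayley graph on which every element of infinite order is loxodromic.*
2. *The mapping class group of a closed orientable surface of genus at least $2$ acts acylindrically on a quasi-tree Cayley graph whose loxodromic elements are exactly the pseudo-Anosov classes.*
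3. *For $n\ge3$, the group $\mathrm{Out}(F_n)$ has a quasi-tree Cayley graph whose loxodromic elements are exactly the fully irreducible elements, and these are all WPD.*
4. *If a group has a universal acylindrical action in the sense of [O, §6], that is, one in which every generalized loxodromic element is loxodromic, then it has one on a quasi-tree Cayley graph.*

Two restrictions in the theorems are necessary. First, (e) forces $H_i$ to be virtually free, since a finitely generated group that embeds quasi-isometrically in a tree is virtually free. Second, the action in Theorem 3 cannot always be made acylindrical. The free product of the groups $\langle x_n\rangle\times\mathbb Z/n$, $n\ge1$, acts on a tree with finite edge stabilizers on which every $x_n$ is loxodromic and WPD. No acylindrical action makes all the $x_n$ loxodromic [O, Corollary 6.9 and Example 6.10].

### Method

We join two points of $X$ by an edge when some geodesic between them never follows an axis for many periods. The main step, Proposition 3.2, shows that such geodesics are abundant: if $p\in[x,y]$, then every path from $x$ to $y$ can be reached from $p$ by one of them. This gives the bottleneck property directly.

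Several ingredients are borrowed. Coning off pairs of points that no obstacle separates is the idea of [BBF] and [O, §5]. Kapovich [Ka] coned off aperiodic words to obtain a purely loxodromic acylindrical action of a free group. Avoiding obstacles scale by scale is in the spirit of Schmidt's games [Sc] and of the aperiodic geodesics of Schroeder and Weil [SW]. Lemma 4.2 is a version of a standard commutator argument; compare [BFu, Proposition 6].

## 2. Preliminaries

We write $A^{+r}$ for the set of points at distance at most $r$ from some point of $A$, and $(x,y)_p$ for the Gromov product. Geodesics have unit speed. A *line* is an isometric embedding $\ell\colon\mathbb R\to X$, or its image. Standard facts on hyperbolic spaces, including the Morse lemma, are in [BH, Chapter III.H].

### Normalization

In proving Theorems 2 and 3 we may assume the following two properties.

**(L)** Every loxodromic element has bounded displacement on some line.

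**(T)** If $\alpha,\beta$ are geodesics from $p$ to $a,b$, then $|\alpha(s)-\beta(s)|\le1$ for $0\le s\le(a,b)_p$.

To obtain (L), replace $X$ by the ultralimit of the constant sequence $(X,o)$ along a non-principal ultrafilter. This space is geodesic and satisfies the same four-point inequality, so it is hyperbolic. It contains $X$ isometrically and equivariantly. If $g$ is loxodromic, then by the Morse lemma the geodesics $[g^{-n}o,g^no]$ pass uniformly close to $o$ and stay uniformly close to $\langle g\rangle o$. Their ultralimit is a line on which $g$ has bounded displacement.

Uniform WPD persists. Indeed, finitely many elements of $G_\varepsilon(x,h^Mx)$, where $x=(x_n)$, all lie in $G_{\varepsilon+1}(x_n,h^Mx_n)$ for some $n$. All other hypotheses and conclusions depend only on the orbit $Go$.

Rescaling the metric now gives (T).

By (T), triangles are $1$-slim, quadrilaterals are $2$-slim, and
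$$(x,z)_p\ge\min\{(x,y)_p,(y,z)_p\}-1,\qquad d(p,[x,y])\le(x,y)_p+1. \tag{1}$$
In the notation of (T), the triangle inequality also gives
$$|\alpha(s)-\beta(s)|\ge 2\big(s-(a,b)_p\big) \tag{2}$$
whenever both points are defined.

### Fellow travelling

**Lemma 2.1.** *Let $\gamma=[x,y]$, $\gamma'=[x',y']$ and $\eta=[x,y']$ be parametrized from $0$. Put*
$$a=(x',y')_x,\qquad b=(y,y')_x,\qquad \sigma=|x'-y'|-|x-y'|.$$
*Then $|\gamma(s)-\eta(s)|\le1$ for $0\le s\le b$, and $|\eta(s)-\gamma'(s+\sigma)|\le1$ for $a\le s\le|x-y'|$. Moreover, $\eta(a)\in[x,x']^{+1}$ and $\gamma(b)\in[y,y']^{+1}$.*

*Proof.* Apply (T) at the vertices of the triangles $x,y,y'$ and $x,x',y'$. ∎

**Lemma 2.2.**

*(a) If also $|x-x'|,|y-y'|\le r$, then $|\sigma|\le r$, and $|\gamma(s)-\gamma'(s+\sigma)|\le2$ for $r\le s\le|x-y|-r$.*

*(b) Suppose the endpoints of a geodesic $\gamma\colon[u,v]\to X$ lie in $\ell^{+r}$, where $\ell$ is a line. After reparametrizing $\ell$ isometrically, $|\gamma(s)-\ell(s)|\le2$ on $[u+r,v-r]$.*

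*(c) $G_\varepsilon(x,y)\subseteq G_{3\varepsilon+2}([x,y])$.*

*Proof.* In (a) we have $a\le r$ and $b\ge|x-y|-r$, so Lemma 2.1 applies. Part (b) is (a) applied to a subsegment of $\ell$. For (c), let $f\in G_\varepsilon(x,y)$. Points within $\varepsilon$ of $x$ or $y$ are moved by at most $3\varepsilon$. By (a) with $\gamma'=f\gamma$, the other points are moved by at most $\varepsilon+2$. ∎

Call two lines *parallel* if their Hausdorff distance is finite. By (b), it is then at most $2$.

### Periodic lines

We say that $g$ *translates $\ell$ by $\tau\in\mathbb R$* if $|g\ell(s)-\ell(s+\tau)|\le2$ for all $s$. Then $g^{-1}$ translates $\ell$ by $-\tau$.

If $g$ has bounded displacement on $\ell$, then it translates $\ell$ by some $\tau$. To see this, apply Lemma 2.2(a) to $g\ell$ and $\ell$ on $[-n,n]$, and take a convergent subsequence of the resulting shifts.

So if $g$ translates $\ell$ by $\tau$, then each $g^n$ translates $\ell$ by some $\tau_n$, where we take $\tau_0=0$. The triangle inequality gives $|\tau_{n+1}-\tau_n-\tau|\le6$. If $\tau\ge100$, then
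$$\tau/2\le\tau_{n+1}-\tau_n\le2\tau\qquad(n\in\mathbb Z). \tag{3}$$
In this case $g$ is loxodromic, and its orbits are at finite Hausdorff distance from $\ell$.

A line is *periodic* if some element translates it by at least $100$. Its *period* $t(\ell)$ is the least integer $t$ such that some element translates it by a number in $[100,t]$. The period is unchanged by reparametrization and by the action of $G$.

By (L), every loxodromic element $g$ translates some line. A power of $g$ translates that line by at least $100$, so the line is periodic. We call it an *axis* of $g$.

**Lemma 2.3.** *Suppose that $d=|u-hu|\ge120$ and $(h^{-1}u,hu)_u\le4$. Then $h$ is loxodromic. If $h$ translates a line $\ell$ by $\tau$, then $u\in\ell^{+9}$ and $\big||\tau|-d\big|\le20$.*

*Proof.* Put $u_n=h^nu$. We show by induction that $(u_{-n},u_1)_u\le5$ for $n\ge1$. The case $n=1$ is given. If the bound holds for $n$, then
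$$(u_{-n-1},u_{-1})_u=(u_{-n},u)_{u_1}=d-(u_{-n},u_1)_u\ge d-5.$$
Since $(u_{-1},u_1)_u\le4$, inequality (1) gives the bound for $n+1$.

It follows that $|u-u_{n+1}|\ge|u-u_n|+d-10$, so $h$ is loxodromic.

The same argument for $h^{-1}$ gives $(u_n,u_1)_u\ge d-5$. By (1) we get $(u_{-n},u_n)_u\le6$, so $u$ is within $7$ of a point of $[u_{-n},u_n]$. The points $u_n$ stay at bounded distance from $\ell$. For large $n$, Lemma 2.2(b) therefore gives $u\in\ell^{+9}$. The estimate for $\tau$ follows from the triangle inequality. ∎

**Lemma 2.4.** *If $g$ is loxodromic and WPD, then the action is acylindrical along $\langle g\rangle$.*

*Proof.* By the Morse lemma there is $\kappa$ such that $g^io\in[o,g^no]^{+\kappa}$ whenever $0\le i\le n$. Given $\varepsilon$, put $\varepsilon'=3\varepsilon+2+2\kappa$, and choose $M$ such that $G_{\varepsilon'}(o,g^Mo)$ is finite. By Lemma 2.2(c), this set contains $G_\varepsilon(o,g^no)$ for all $n\ge M$. Conjugating by powers of $g$ gives the claim. ∎

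## 3. Avoidable families give quasi-trees

This section does not use the group. A *path* is a continuous map from a compact interval, possibly a point, to $X$. Given $p\in X$, the *depth* of a path $P$ is
$$\operatorname{depth}_p(P)=\min_{a,b\in P}(a,b)_p .$$
We will use the following observation repeatedly.

**Shrinking.** If $z\in P$ and $\operatorname{depth}_p(P)\le r\le|p-z|$, then $P$ has a subpath $P'$ that contains $z$ and has depth exactly $r$. Indeed, depth depends continuously on the endpoints of the parameter interval, and the constant path at $z$ has depth $|p-z|$. By (T), any two geodesics from $p$ to points of $P'$ are within $1$ of each other at every time in $[0,r]$.

**Definition 3.1.** Let $W,c>0$. A family $\mathcal A$ of subsets of $X$ is *$(W,c)$-avoidable* if the following holds. Let $p\in X$, and let $P$ be a path of depth $r\ge W$ all of whose points are at distance at least $r+c$ from $p$. Then $P$ has a subpath $P'$ of depth $r+c$ such that
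$$\beta([r-W,r+c])\not\subseteq A^{+4}$$
for every $A\in\mathcal A$ and every geodesic $\beta$ from $p$ to a point of $P'$.

Avoidability passes to subfamilies. By shrinking, it persists when $c$ is increased.

For the rest of this section, fix families $\mathcal A_j$, $j\ge1$, such that $\mathcal A_j$ is $(W_j,c)$-avoidable, with the same $c$ for all $j$. Fix lengths
$$L_j\ge\max\{1000,\;W_j+(2^j+1)c\}. \tag{4}$$
Call a geodesic segment *good* if, for every $j$ and every $A\in\mathcal A_j$, it has no subsegment of length $L_j$ contained in $A^{+4}$. Subsegments of good segments are good.

**Proposition 3.2.** *Let $p$ lie on a geodesic $[x,y]$, and let $P$ be any path from $x$ to $y$. Then some point of $P$ is joined to $p$ by a good geodesic.*

*Proof.* We construct nested subpaths $P=P_0\supseteq P_1\supseteq\cdots$ with $\operatorname{depth}_p(P_n)=nc$. The depth of $P_0$ is $0$ because $(x,y)_p=0$.

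Each integer $n\ge1$ satisfies $n\equiv2^{j-1}\pmod{2^j}$ for exactly one $j=j(n)\ge1$. We devote step $n$ to the family $\mathcal A_{j(n)}$.

Suppose $P_n$ has been constructed. If it contains a point $z$ with $|p-z|<(n+1)c$, stop. Otherwise, if $n\ge1$ and $nc\ge W_{j(n)}$, let $P_{n+1}$ be given by the avoidability of $\mathcal A_{j(n)}$. In the remaining cases, let $P_{n+1}$ be any subpath of depth $(n+1)c$.

Since $P$ is bounded, the construction stops at some index $n_*$, with a point $z\in P_{n_*}$ such that $|p-z|<(n_*+1)c$. Let $\beta$ be a geodesic from $p$ to $z$. Suppose that $\beta([a,a+L_j])\subseteq A^{+4}$ for some $A\in\mathcal A_j$. Choose $n$ with $j(n)=j$ and
$$a+W_j\le nc<a+W_j+2^jc.$$
By (4), we have $[nc-W_j,(n+1)c]\subseteq[a,a+L_j]$. In particular $(n+1)c\le|p-z|$, so $n<n_*$.

Thus $P_{n+1}$ was chosen using the avoidability of $\mathcal A_j$, and $z\in P_{n+1}$. This contradicts $\beta([nc-W_j,(n+1)c])\subseteq A^{+4}$. Hence $\beta$ is good. ∎

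Let $Z$ be the graph with vertex set $X$ in which distinct points are adjacent when a good geodesic joins them. Write $\rho$ for its metric. Short geodesics are good, so
$$\rho(x,y)\le1\ \text{ if }|x-y|\le100,\qquad \rho(x,y)\le|x-y|+1\ \text{ always}. \tag{5}$$
In particular, as $p$ moves along a geodesic $[x,y]$ of $X$, the function $\rho(x,p)$ takes every integer value between $0$ and $\rho(x,y)$.

**Proposition 3.3.**

*(a) If $p\in[x,y]$, then $\rho(x,p)+\rho(p,y)\le\rho(x,y)+4$.*

*(b) $Z$ is a quasi-tree.*

*(c) If $[x,y]\subseteq A\in\mathcal A_j$, then $|x-y|\le5L_j(\rho(x,y)+1)$.*

*Proof.* Let $p\in[x,y]$, and take any edge path from $x$ to $y$ in $Z$. Replacing its edges by good geodesics gives a path in $X$. By Proposition 3.2, this path contains a point $z$ with $\rho(p,z)\le1$. The point $z$ is within $\rho$-distance $1$ of a vertex of the edge path. This proves:

$(*)$ *Every edge path from $x$ to $y$ has a vertex within $\rho$-distance $2$ of $p$.*

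Applying $(*)$ to a geodesic of $Z$ gives (a).

For (b) we use Manning's bottleneck criterion [Ma, Theorem 4.6], in the following form (see [BBFS, §3]). A connected graph is a quasi-tree if there is a constant $B$ such that any two vertices are joined by a path lying in the $B$-neighbourhood of every other path between them.

Let $x=x_0,\dots,x_n=y$ be a geodesic of $Z$, and let $0\le m\le n$. Choose $p\in[x,y]$ with $\rho(x,p)=m$. By $(*)$, some $x_i$ satisfies $\rho(p,x_i)\le2$. Then $|i-m|\le2$, so $\rho(p,x_m)\le4$. By $(*)$ again, every edge path from $x$ to $y$ passes within $6$ of $x_m$. This proves (b).

For (c), suppose first that $|x-y|\ge5L_j$ and $\rho(x,y)\le4$. By slimness of triangles, $[x,y]$ is covered by the $2$-neighbourhoods of at most four good geodesics. One of these, say $\beta$, comes within $2$ of two points of $[x,y]$ that are at least $5L_j/4$ apart. The corresponding subsegment of $\beta$ has length at least $5L_j/4-4\ge L_j$. By slimness of quadrilaterals it lies in $[x,y]^{+4}\subseteq A^{+4}$. This contradicts the goodness of $\beta$.

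So the endpoints of any geodesic in $A$ of length at least $5L_j$ are at $\rho$-distance at least $5$. If $|x-y|\ge5nL_j$ with $n\ge1$, cut $[x,y]$ into $n$ such pieces. Part (a) gives $\rho(x,y)\ge5n-4(n-1)\ge n$, and (c) follows. ∎

## 4. Two kinds of avoidable family

Call a geodesic segment $\gamma$ *$N$-rigid* if $|G_{200}(\gamma)|\le N$. Any segment containing an $N$-rigid segment is $N$-rigid.

For $\lambda>0$ and an integer $N\ge1$, call a set $A\subseteq X$ *$(\lambda,N)$-rigid* if every geodesic segment of length $\lambda$ in $A^{+10}$ is $N$-rigid. This property is $G$-invariant and persists when $\lambda$ or $N$ is increased.

### Rigid periodic lines

**Lemma 4.1.** *Suppose that $h$ translates $\ell$ by a number in $[100,t]$.*

*(a) If $M\ge 1$ and $|G_{212}(\ell(0),h^M\ell(0))|\le N$, then $\ell$ is $((2M+3)t,N)$-rigid.*

*(b) If $A$ is $(\lambda,N)$-rigid and $\ell$ has a subsegment of length $\lambda$ in $A^{+6}$, then $\ell$ is $(\lambda+3t,N)$-rigid.*

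*Proof.* Let $h^n$ translate $\ell$ by $\tau_n$. Let $J\subset\mathbb R$ be a compact interval, and let $\gamma\subseteq\ell^{+10}$ be a geodesic of length at least $|J|+3t$.

By Lemma 2.2(b), we can parametrize $\gamma$ so that $|\gamma(s)-\ell(s)|\le2$ on an interval of length $|J|+3t-20\ge|J|+2t$. By (3), this interval contains $J+\tau_n$ for some $n$. Hence
$$|\gamma(s+\tau_n)-h^n\ell(s)|\le4\qquad(s\in J). \tag{6}$$

For (a), take $J=[0,\tau_M]$, which has length at most $2Mt$. If $f\in G_{200}(\gamma)$, then by (6) the element $h^{-n}fh^n$ moves $\ell(0)$ and $\ell(\tau_M)$ by at most $208$. It therefore lies in $G_{212}(\ell(0),h^M\ell(0))$. So there are at most $N$ such $f$.

For (b), take $J$ of length $\lambda$ with $\ell(J)\subseteq A^{+6}$. By (6), $\gamma$ has a subsegment of length $\lambda$ in $(h^nA)^{+10}$, and this subsegment is $N$-rigid. ∎

**Lemma 4.2.** *Let $\ell,\ell'$ be periodic lines with periods $t,t'$, and suppose that $\ell$ is $(\lambda,N)$-rigid. If $\ell^{+10}\cap(\ell')^{+10}$ contains two points at distance at least $\lambda+2Nt+t'+60$, then $\ell$ and $\ell'$ are parallel.*

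*Proof.* Put $T=\lambda+2Nt+t'$. The line $\ell$ has a subsegment of length at least $T+40$ with endpoints in $(\ell')^{+20}$. By Lemma 2.2(b), we may parametrize the lines so that $|\ell(s)-\ell'(s)|\le2$ on $[0,T]$.

Let $g$ translate $\ell$ by a number in $[100,t]$, and let $h$ translate $\ell'$ by $\tau'\in[100,t']$. Then
$$|h\ell(s)-\ell(s+\tau')|\le6\qquad(0\le s\le T-t').$$
For $0\le i\le N$, the element $g^i$ translates $\ell$ by some $\tau_i\in[0,2Nt]$, by (3). So for $s\in[0,\lambda]$, both $hg^i\ell(s)$ and $g^ih\ell(s)$ are within $8$ of $\ell(s+\tau_i+\tau')$.

The $N+1$ elements $h^{-1}g^{-i}hg^i$ therefore lie in $G_{16}(\ell([0,\lambda]))$, which has at most $N$ elements. Two of them coincide, so $h$ commutes with $g^m$ for some $m\ge1$.

It follows that $g^m$ has constant displacement on the orbit $\langle h\rangle\ell'(0)$, and hence bounded displacement on $\ell'$. So $\ell$ and $\ell'$ are both axes of $g^m$. Both are at finite Hausdorff distance from an orbit of $\langle g^m\rangle$, so they are parallel. ∎

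Let $\mathcal R_j$ be the family of all periodic lines $\ell$ that are $(\lambda,N)$-rigid for some $\lambda,N$ with
$$\lambda+2N\,t(\ell)\le2^j .$$
The essential point of the next lemma is that the second constant does not depend on $j$.

**Lemma 4.3.** *The family $\mathcal R_j$ is $(2^{j+1}+60,\,100)$-avoidable.*

*Proof.* Put $W=2^{j+1}+60$ and $c=100$, and let $p,P,r$ be as in Definition 3.1. Choose $a,b\in P$ with $(a,b)_p=r$, and geodesics $\alpha,\beta$ from $p$ to $a,b$. Put $J=[r-W,r+c]$.

We claim that at least one of $\alpha(J)$ and $\beta(J)$ is not contained in $\ell^{+5}$ for any $\ell\in\mathcal R_j$. The lemma then follows by shrinking $P$ around the corresponding point to depth $r+c$.

Suppose instead that $\alpha(J)\subseteq\ell^{+5}$ and $\beta(J)\subseteq(\ell')^{+5}$, where $\ell,\ell'\in\mathcal R_j$. By (T), the points $\alpha(r-W)$ and $\alpha(r)$ lie within $6$ of both lines. By Lemma 4.2 the lines are parallel, so $\beta(J)\subseteq\ell^{+7}$.

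Choose $\ell(u),\ell(v),\ell(w_1)$ within $5$ of $\alpha(r-W),\alpha(r),\alpha(r+c)$, respectively. Choose $\ell(w_2)$ within $7$ of $\beta(r+c)$. Orient $\ell$ so that $u\le v$. For $i=1,2$ we have
$$v-u\le W+10,\qquad |w_i-u|\ge W+c-13,\qquad \big||w_i-v|-c\big|\le13 .$$
The first two inequalities exclude $w_i\in[u,v]$, and the last two exclude $w_i<u$. So $w_1,w_2>v$, and $|w_1-w_2|\le26$.

Hence $|\alpha(r+c)-\beta(r+c)|\le38$. By (2), this distance is at least $2c=200$, a contradiction. ∎

### Virtually free subgroups

Let $H_1,\dots,H_k$ be as in Theorem 2. By the Morse lemma there is $q$ such that, for each $i$, every geodesic with endpoints in $H_io$ lies in $B_i=(H_io)^{+q}$. Put
$$\mathcal B=\{gB_i: g\in G,\ 1\le i\le k\}.$$

**Lemma 4.4.** *The members of $\mathcal B$ are all $(\lambda_0,N_0)$-rigid for some $\lambda_0,N_0$. The family $\mathcal B$ is $(W,c)$-avoidable for some $W,c$.*

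*Proof.* The endpoints of a geodesic $\gamma\subseteq B_i^{+10}$ are within $q+10$ of points of $H_io$. Elements of $G_{200}(\gamma)$ move those points by at most $220+2q$. So rigidity follows from acylindricity along $H_i$.

For avoidability, put $q'=q+5$.

*Step 1. There are $W$ and $\nu\ge1$ such that, whenever $|x-y|=W$, at most $\nu$ members $B\in\mathcal B$ satisfy $x,y\in B^{+5}$.*

Fix $i$, and consider such a translate $B=gB_i$. We can choose the representative $g$ and an element $h\in H_i$ so that $|x-go|\le q'$ and $|y-gho|\le q'$. Then
$$W-2q'\le|o-ho|\le W+2q'.$$
Since $H_i$ is undistorted, $h$ lies in a finite set depending only on $W$ and $i$. If two translates $gB_i$ and $g'B_i$ give the same $h$, then $g^{-1}g'\in G_{2q'}(o,ho)$. For $W$ large, this set has bounded size by acylindricity along $H_i$. This proves Step 1.

*Step 2. There is $c_0\ge 1$ with the following property. Let $B\in\mathcal B$, and let $P$ be a path of depth $r$ all of whose points are at distance at least $r+c_0$ from $p$. Then some geodesic $\beta$ from $p$ to a point of $P$ satisfies $\beta(r+c_0)\notin B^{+5}$.*

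Suppose this fails for some $c_0\ge1$. After translating, we may assume $B=B_i$. Choose $z_0,\dots,z_n\in P$ with $(z_0,z_n)_p=r$ and $|z_m-z_{m+1}|\le1$. Let $y_m$ be the point at time $r+c_0$ on a geodesic $[p,z_m]$. By (T), $|y_m-y_{m+1}|\le3$. By (2), $(y_0,y_n)_p\le r$.

Choose $h_m\in H_i$ with $|h_mo-y_m|\le q'$. Consecutive $h_m$ are at uniformly bounded distance in a word metric on $H_i$. The Cayley graph of $H_i$ is a quasi-tree, so a word geodesic from $h_0$ to $h_n$ lies uniformly close to $\{h_0,\dots,h_n\}$. By the Morse lemma,
$$[h_0o,h_no]\subseteq\{y_0,\dots,y_n\}^{+\kappa}$$
for a constant $\kappa$ independent of $p$, $P$ and $c_0$.

Thus $d(p,[h_0o,h_no])\ge r+c_0-\kappa$. By (1), the same distance is at most $r+2q'+1$. So any $c_0>\kappa+2q'+1$ has the required property.

*Step 3.* Put $c=\nu c_0$, and let $p,P,r$ be as in Definition 3.1. Fix a geodesic $\alpha$ from $p$ to a point of $P$. If some geodesic $\beta$ from $p$ to $P$ satisfies $\beta([r-W,r])\subseteq B^{+4}$, then $\alpha(r-W),\alpha(r)\in B^{+5}$. By Step 1, at most $\nu$ members $B$ have this property.

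Treat these members one at a time. For the $m$-th member $B$, apply Step 2 to the current subpath, and shrink it around the resulting endpoint to depth $r+mc_0$. Every geodesic from $p$ to the new subpath is then outside $B^{+4}$ at time $r+mc_0$. Finally, shrink to depth $r+c$ if necessary. ∎

## 5. The construction

We choose $G$-invariant families $\mathcal A_j$ in one of two ways.

**Setting I (for Theorem 2).** Let $M_1,N_1$ be the constants in the definition of uniform WPD for $\varepsilon=212$. Put
$$\mu=\max\{2M_1+3,\ \lambda_0+3,\ 6\},\qquad N=\max\{N_0,N_1\}.$$
Let $\mathcal P$ be the set of *all* periodic lines $\ell$ that are $(\mu\,t(\ell),N)$-rigid. Define
$$\mathcal A_1=\mathcal B,\qquad \mathcal A_j=\{\ell\in\mathcal P:(\mu+2N)\,t(\ell)\le2^j\}\subseteq\mathcal R_j\quad(j\ge2).$$

Every axis $\ell$ of an element $g\in\mathcal L$ belongs to $\mathcal P$. Indeed, an element that translates $\ell$ by a number in $[100,t(\ell)]$ is loxodromic with the same limit points as $g$, so Lemma 4.1(a) applies. The other lines of $\mathcal P$ are included because they are needed in the proof of acylindricity.

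**Setting II (for Theorem 3).** Put $\mathcal A_1=\varnothing$ and $\mathcal A_j=\mathcal R_j$ for $j\ge2$.

Every axis $\ell$ of a loxodromic WPD element $g$ belongs to some $\mathcal A_j$. Indeed, let $h$ be a power of $g$ that translates $\ell$ by at least $100$. By Lemma 2.4, the set $G_{212}(\ell(0),h^M\ell(0))$ is finite for large $M$, so Lemma 4.1(a) applies.

In both settings, Lemmas 4.3 and 4.4 give a single $c$ such that each $\mathcal A_j$ is $(W_j,c)$-avoidable, with $W_j=2^{j+1}+60$ for $j\ge2$. Put
$$L_j=2^jK,$$
where $K\ge1000$ is large enough for (4) to hold for all $j$. In Setting I we also require $L_1\ge\lambda_0+q+100$.

Let $(Z,\rho)$ be the quasi-tree of Section 3. Since the families are $G$-invariant, $G$ acts on $Z$.

**Lemma 5.1.** *Every vertex of $Z$ is within $\rho$-distance $1$ of $Go$.*

*Proof.* Given $x\in X$, choose $y\in Go$ with $|x-y|\le d(x,Go)+1$. We show that $\gamma=[x,y]$ is good. Suppose it has a subsegment of length $L_j$ in $A^{+4}$, where $A\in\mathcal A_j$.

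If $j=1$, the initial point of this subsegment is within $q+4$ of $Go$. Then $d(x,Go)\le|x-y|-L_1+q+4$, contradicting the choice of $y$.

If $j\ge2$, then $A$ is a periodic line $\ell$. Parametrize it so that $|\gamma(s)-\ell(s)|\le2$ on an interval of length $L_j-8\ge t(\ell)$. Let $h$ translate $\ell$ by $\tau\in[100,t(\ell)]$. For a suitable $s$ we have $|h\gamma(s)-\gamma(s+\tau)|\le6$. Hence
$$d(x,Go)\le|hx-y|\le s+6+(|x-y|-s-\tau)\le|x-y|-94,$$
which is again a contradiction. ∎

Put $S=\{g\in G:\rho(o,go)\le3\}$. Approximating the vertices of a geodesic of $Z$ by orbit points shows that $S$ generates $G$ and that
$$\tfrac13\rho(o,go)\le|g|_S\le\rho(o,go)+1. \tag{7}$$
So $\Gamma=\Gamma(G,S)$ is equivariantly quasi-isometric to $Z$. We obtain the following.

- $\Gamma$ is a quasi-tree, by Proposition 3.3(b).
- Property (c) of Theorem 1 holds, by (5) and (7).
- Every loxodromic element with an axis in some $\mathcal A_j$ is loxodromic on $\Gamma$, by Proposition 3.3(c). This covers $\mathcal L$ in Setting I and all loxodromic WPD elements in Setting II.
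- In Setting I, each $H_i$ is undistorted in $\Gamma$. This follows from Proposition 3.3(c), because $[o,ho]\subseteq B_i$ for $h\in H_i$.

## 6. Acylindricity

**Proposition 6.1.** *Let $\varepsilon\ge1$ be an integer, and let $\rho(x,y)\ge6\varepsilon+42$. In both settings the set*
$$F=\{f\in G:\rho(x,fx)\le\varepsilon,\ \rho(y,fy)\le\varepsilon\}$$
*is finite. In Setting I we have $|F|\le C\varepsilon$, where $C$ is independent of $x$, $y$ and $\varepsilon$.*

*Proof.* Let $\gamma\colon[0,T]\to X$ be a geodesic from $x$ to $y$. For $f\in G$, put $\sigma(f)=T-|fx-y|$.

*Step 1: a middle interval.* Put $\varphi(s)=\rho(x,\gamma(s))$. By Proposition 3.3(a),
$$0\le\rho(\gamma(s),\gamma(s'))\le\varphi(s')-\varphi(s)+4\qquad(s\le s'). \tag{8}$$
Let $m=\lfloor\rho(x,y)/2\rfloor$, so that $m\ge3\varepsilon+21$. Choose $s_-,s_0,s_+$ at which $\varphi$ takes the values $m-\varepsilon-6$, $m$ and $m+\varepsilon+6$. By (8), $s_-<s_0<s_+$. Put $I=[s_-,s_+]$.

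Inequality (8) also gives the following.

(i) Every $s$ with $|\varphi(s)-m|\le\varepsilon+1$ lies in $I$.

(ii) If $s\in I$, then $|\varphi(s)-m|\le\varepsilon+10$. Hence $\gamma(s)$ is at $\rho$-distance more than $2\varepsilon+10$ from both $x$ and $y$.

(iii) $2\varepsilon+12\le\rho(\gamma(s_-),\gamma(s_+))\le2\varepsilon+16$.

By (iii), $\gamma(I)$ is not good. Fix $j$ and $A\in\mathcal A_j$ such that $\gamma(I)$ has a subsegment of length $L_j$ in $A^{+4}$. Then $\gamma(I)$ is $N'$-rigid for some finite $N'$. In Setting I we can take $N'=N$.

*Step 2: elements of small displacement shift $\gamma(I)$.* We claim that if $\rho(x,hx),\rho(y,hy)\le2\varepsilon$, then
$$|h\gamma(s)-\gamma(s+\sigma(h))|\le2\qquad(s\in I). \tag{9}$$

Apply Lemma 2.1 with $\gamma'=h^{-1}\gamma$, and use its notation. The shift $\sigma$ there is $\sigma(h)$. By Proposition 3.3(a), every point of $[y,y']$ is within $\rho$-distance $2\varepsilon+4$ of $y$. So $\rho(y,\gamma(b))\le2\varepsilon+5$. Similarly, $\rho(x,\eta(a))\le2\varepsilon+5$.

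Let $s\in I$. If $s>b$, then $\rho(y,\gamma(s))\le2\varepsilon+9$, contrary to (ii). Thus $s\le b$, and $|\gamma(s)-\eta(s)|\le1$. If $s<a$, then $\rho(x,\eta(s))\le2\varepsilon+9$ and $\rho(x,\gamma(s))\le2\varepsilon+10$, again contrary to (ii). So $a\le s\le b$, and Lemma 2.1 gives (9).

For $f\in F$, inequality (9) at $s_0$ gives $|\varphi(s_0+\sigma(f))-m|\le\varepsilon+1$. By (i),
$$s_0+\sigma(F)\subseteq I. \tag{10}$$

For $f,f'\in F$, inequality (9) also applies to $f'f^{-1}$. Compute $f'\gamma(s_0)=(f'f^{-1})f\gamma(s_0)$ in two ways, using (9) and (10). This gives
$$\big|\sigma(f'f^{-1})-(\sigma(f')-\sigma(f))\big|\le6. \tag{11}$$

*Step 3: nearby shifts.* If $f,f'\in F$ and $|\sigma(f')-\sigma(f)|\le150$, then $f'f^{-1}\in G_{158}(\gamma(I))$ by (9) and (11). So at most $N'$ elements of $F$ have their shift in any given interval of length $150$. By (10), $F$ is finite.

From now on we work in Setting I.

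*Step 4: distant shifts.* Let $f,f'\in F$ satisfy $\Delta=\sigma(f')-\sigma(f)>150$, and put $h=f'f^{-1}$. We will show that
$$|I|\le C_1\varepsilon\Delta \tag{12}$$
for a constant $C_1$ depending only on $K,\mu,N$.

By (11), $\sigma(h)$ is within $6$ of $\Delta$, and $\sigma(h^{-1})$ is within $6$ of $-\Delta$. By (9), every $u\in\gamma(I)$ satisfies
$$\big||u-hu|-\Delta\big|\le8,\qquad(h^{-1}u,hu)_u\le4 .$$
By Lemma 2.3, $h$ is loxodromic, and every axis $\ell'$ of $h$ satisfies
$$\gamma(I)\subseteq(\ell')^{+9},\qquad t(\ell')\le\Delta+29\le2\Delta. \tag{13}$$

We claim that some axis of $h$ belongs to $\mathcal P$. Take any axis $\ell'$ and put $t'=t(\ell')$. By (13) and Lemma 2.2(b), $\ell'$ has a subsegment of length $L_j-18$ in $A^{+6}$. There are three cases.

- Suppose $j=1$, so that $A\in\mathcal B$. By Lemma 4.1(b), $\ell'$ is $(\lambda_0+3t',N)$-rigid. Since $\lambda_0+3t'\le\mu t'$, we have $\ell'\in\mathcal P$.
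- Suppose $A$ is a line $\ell\in\mathcal P$ of period $t\le t'/2$. By Lemma 4.1(b), $\ell'$ is $(\mu t+3t',N)$-rigid. Since $\mu\ge6$, we have $\mu t+3t'\le\mu t'$, so again $\ell'\in\mathcal P$.
- Suppose $A$ is a line $\ell\in\mathcal P$ of period $t>t'/2$. Then
$$L_j-18\ge K(\mu+2N)t-18\ge\mu t+2Nt+t'+60 .$$
By Lemma 4.2, $\ell$ and $\ell'$ are parallel. So $h$ has bounded displacement on $\ell$, and $\ell$ itself is an axis of $h$.

This proves the claim, and we may assume that $\ell'\in\mathcal P$.

Let $j'\ge2$ be least with $\ell'\in\mathcal A_{j'}$. By (13),
$$L_{j'}\le2K(\mu+2N)\,t(\ell')\le4K(\mu+2N)\Delta .$$
Choose points of $\ell'$ within $9$ of $\gamma(s_-)$ and $\gamma(s_+)$. Their distance in $X$ is at least $|I|-18$. By (iii) and (5), their $\rho$-distance is at most $2\varepsilon+18$. Proposition 3.3(c) gives
$$|I|-18\le20K(\mu+2N)\Delta\,(2\varepsilon+19),$$
which proves (12).

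*Step 5: counting.* Choose a maximal subset of $\sigma(F)$ whose elements differ pairwise by more than $150$. By (12), they differ pairwise by at least $|I|/(C_1\varepsilon)$. By (10), there are at most $C_1\varepsilon+1$ of them.

By maximality, $\sigma(F)$ is covered by at most $2(C_1\varepsilon+1)$ intervals of length $150$. Step 3 now gives $|F|\le2N(C_1\varepsilon+1)$. ∎

## 7. Proofs of the main results

**Proof of Theorem 2.** Use Setting I. By Proposition 6.1, the action on $Z$ is acylindrical. By (7), so is the action on $\Gamma$. The other conclusions were proved in Section 5. ∎

**Proof of Theorem 3.** Use Setting II. Section 5 gives (a) and (c), and shows that every loxodromic WPD element of the action on $X$ is loxodromic on $\Gamma$.

Conversely, let $g$ be loxodromic on $\Gamma$, and hence on $Z$. Apply Proposition 6.1 to $o$ and $g^Mo$ with $M$ large. It shows that $g$ is WPD on $Z$, and hence on $\Gamma$. Since $\rho(x,y)\le|x-y|+1$, the element $g$ is also loxodromic and WPD on $X$. ∎

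**Proof of Theorem 1.** For an acylindrical action on a hyperbolic space, the stable translation lengths of the loxodromic elements are bounded below by some $\theta>0$ [Bo, Lemma 2.2]. (The result is stated there for graphs. Every geodesic $G$-space is equivariantly quasi-isometric to a graph.)

Hence $|x-h^Mx|\ge M\theta$ for every loxodromic $h$ and every $x$. By acylindricity, the set $\mathcal L$ of all loxodromic elements is uniformly WPD. The action is also acylindrical along each $H_i$.

Theorem 2 now gives (a), (b), (c), (e) and the "if" part of (d). The "only if" part follows from (c). ∎

**Proof of Corollary 4.** The implication 1 ⇒ 2 is trivial. The implication 2 ⇒ 3 was shown in the proof of Theorem 1. The implication 3 ⇒ 1 is Theorem 2. ∎

**Proof of Corollary 5.**

1. Apply Theorem 1 to a locally finite Cayley graph of the group. The action is acylindrical, and every element of infinite order is loxodromic.
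2. Apply Theorem 1 to the curve graph. It is hyperbolic, and its loxodromic elements are exactly the pseudo-Anosov classes [MM]. The action is acylindrical [Bo].
3. Apply Theorem 3 to the free factor graph. It is hyperbolic, its loxodromic elements are exactly the fully irreducible elements, and these are WPD [BFe].
4. Apply Theorem 1 to the given universal action. ∎
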